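\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cs}{\C^{\times}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\h}{\mf{h}}
\newcommand{\g}{\mf{g}}
\newcommand{\M}{\mf{M}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\textsc{Symplectic resolutions from pairs of root systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ and $R'$ be simply laced root systems. We attach a conical symplectic resolution to every minuscule class of integral pairings between their root lattices. It is a moduli space of framed principal bundles of type $R'$ on the resolved Kleinian singularity of type $R$, and the pairings are its torus fixed points. We determine its second cohomology and its Namikawa hyperplane arrangement, which enter Bellamy's formula for the number of symplectic resolutions. Exchanging $R$ and $R'$ gives a second resolution, and we show that the fixed points, line bundle weights and walls of the two match as symplectic duality predicts. The construction contains the ADE quiver varieties with minuscule framing. It also gives infinite series of pairs in which neither root system has type $A$.
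\end{abstract}
\maketitle

\section{Introduction}

In this article we construct a class of symplectic resolutions and compute the hyperplane arrangements that govern their birational geometry. By a \textit{conical symplectic resolution} we mean a smooth connected symplectic variety $Y$, projective and birational over $X = \Spec \C[Y]$, with a $\Cs$-action that contracts $X$ to a point and gives the symplectic form weight two.

Namikawa \cite{Nam15} showed that the non-affine fibers of the universal Poisson deformation of $Y$ lie over a finite union of hyperplanes $\mc{D}(Y) \subset H^2(Y)$. Bellamy \cite{Bel} used this to express the number of projective symplectic resolutions of $X$ as
\begin{equation}\label{eq:count}
\frac{1}{|W|} \dim H^*(H^2(Y) \smallsetminus \mc{D}(Y)),
\end{equation}
where $W$ is the Namikawa Weyl group. He treats quotient singularities, for which he identifies $\mc{D}(Y)$ by means of Calogero--Moser spaces, but the counting argument of \cite[Section 4.1]{Bel} applies to every $Y$.

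Few families of conical symplectic resolutions are known; see the lists in \cite{BPW,Kam}. Symplectic duality \cite{BLPW} predicts that many of them come in pairs $(Y,Y^!)$, with $\mc{D}(Y)$ given by the tangent weights of a torus acting on $Y^!$. The familiar pairs in which both members are smooth arise from nilpotent cones, or from Hamiltonian reduction by tori and general linear groups. We give a construction whose input is symmetric in two root systems, so that it always produces both members of a pair.

Let $R$ be an irreducible simply laced root system, with roots of square length two, and let $Q \subset P \subset \h$ be its root lattice, weight lattice and complex span. Let $R'$, $Q'$, $P'$, $\h'$ be a second such system. An element $\nu \in P \otimes P'$ is the same as a pairing $Q \times Q' \to \Z$. If $\beta \in R$ and $\alpha \in R'$ satisfy $\nu(\beta,\alpha) = 2$, we call
$$
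\nu \longmapsto \nu - \beta \otimes \alpha
$$
a \textit{switch}. Switches are reversible and preserve length, so they divide $P \otimes P'$ into finite classes. A class $\mc{M}$ is \textit{minuscule} if
$$
|\nu(\beta,\alpha)| \le 2 \quad \textrm{for all } \nu \in \mc{M}, \ \beta \in R, \ \alpha \in R'.
$$
Since $|\nu - \beta \otimes \alpha|^2 = |\nu|^2 - 2\nu(\beta,\alpha) + 4$, a shortest vector in any coset of $Q \otimes Q'$ lies in a minuscule class.

Let $G$ be the adjoint group of type $R'$ and $T$ its maximal torus, with character lattice $Q'$. For a weight $x$ of either root system, put $d(x) = \frac{1}{2}(|x|^2 - |\bar{x}|^2)$, where $\bar{x}$ is a shortest weight congruent to $x$ modulo the root lattice.

\begin{thm}\label{thm:main}
Each minuscule class $\mc{M}$ determines a conical symplectic resolution $Y = Y(\mc{M})$, with a Hamiltonian action of $T$ commuting with $\Cs$, such that $Y^T = \mc{M}$. The weights of $T$ on the tangent space at $\nu$ are the roots $\alpha \in R'$, with multiplicities $d(\nu(-,\alpha))$.
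\end{thm}

The variety $Y$ is a component of the moduli space of framed $G$-bundles on the minimal resolution of the Kleinian singularity of type $R$. Conversely, we obtain every component that contains a $T$-bundle and in which bundles cannot degenerate to singular sheaves; see Proposition \ref{prop:converse}.

To describe $\mc{D}(Y)$, define an \textit{$\alpha$-block} of $\mc{M}$ to be a class for the switches that involve a fixed root $\alpha \in R'$. Consider the functions $f : \mc{M} \to \h'$ with the following property: for every $\alpha$ and every $\alpha$-block there exists $\lambda \in \h$ such that $f(\nu) - \nu(\lambda,-)$ is constant on the block. Let $\mf{c}$ be the space of these functions modulo constants.

\begin{thm}\label{thm:count}
Restriction to the fixed points gives an isomorphism $H^2(Y) \simeq \mf{c}$. It identifies $\mc{D}(Y)$ with the union $\mc{D}$ of the hyperplanes $\{ f(\nu) = f(\nu') \}$, where $\nu \mapsto \nu'$ runs over the switches in $\mc{M}$. Hence $X$ has exactly $|W|^{-1} \dim H^*(\mf{c} \smallsetminus \mc{D})$ projective symplectic resolutions.
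\end{thm}

\subsection{Exchanging the root systems}

The transpose of a minuscule class is minuscule. Theorem \ref{thm:main} therefore gives a second resolution $Y^!$, acted on by a torus with Lie algebra $\h$, whose fixed point set is again $\mc{M}$. Let $N^!_{\nu} \subset T_{\nu} Y^!$ be the sum of the weight spaces for the positive roots of $R$. We write $t$ for the equivariant parameter of $\Cs$.

\begin{thm}\label{thm:dual}
There is a linear map $\mu : \h \to H^2_{T \times \Cs}(Y)$ such that, for all $\lambda \in \h$:
\begin{enumerate}
\item $\mu(\lambda)|_{\nu} = \nu(\lambda,-) - t \, \tr(\lambda, N^!_{\nu})$ for every $\nu \in \mc{M}$;
\item the image of $\mu(\lambda)$ in $H^2(Y)$ lies in $\mc{D}(Y)$ if and only if some tangent weight of $Y^!$ vanishes on $\lambda$.
\end{enumerate}
The same statements hold with $Y$ and $Y^!$ exchanged.
\end{thm}

Up to sign conventions, (1) is the condition on line bundle weights in Hikita's definition of a dual pair \cite[Definition 3.2]{Hik}. Statement (2) is the exchange of K\"ahler and equivariant walls expected of symplectic duals \cite{BLPW,Kam}. If $R'$ has type $A$, the varieties $Y$ include the quiver varieties of type $R$ with minuscule framing. In the following series, neither root system need have type $A$.

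\begin{prop}\label{prop:series}
Let $R = D_{2m}$ with $m \ge 2$, and let $\omega$ be a minuscule fundamental weight of $R'$, with flag variety $G/P_{\omega}$. The class of $(e_1 + \cdots + e_{2m}) \otimes \omega$ is minuscule, the group $G$ acts on $Y$, and
$$
\dim Y = 2m \dim G/P_{\omega}, \qquad \dim Y^! = 2m(2m-1) \, d(2\omega).
$$
For $R' = E_7$ these dimensions are $54m$ and $6m(2m-1)$, and both varieties have Euler characteristic $(56^{2m} + 63 \cdot 8^{2m})/128$.
\end{prop}

The idea of exchanging the gauge group with the Kleinian singularity comes from M-theory on a product of two ALE spaces \cite{PZ}; see also \cite{Dey,Mek}. Moduli spaces of instantons on ALE spaces, and their completeness in the absence of bubbling, were studied by Nakajima \cite{Nak90}. For classical groups they are fixed loci of involutions on quiver varieties \cite{Nak18,Li}. Henderson \cite{Hen} relates the binary dihedral case, on the unresolved orbifold, to an involution of the affine Grassmannian. What we add is a criterion for the absence of bubbling that holds for all simply laced groups and is symmetric in $R$ and $R'$, together with Theorems \ref{thm:count} and \ref{thm:dual}. We know of no earlier appearance of the pairs in Proposition \ref{prop:series} for $R' = E_6$ or $E_7$.

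We do not prove Koszul duality of the two categories $\mc{O}$, which is part of the definition of symplectic duality in \cite{BLPW}, and we do not give a combinatorial formula for $W$. Nor do we assert that $T$ is a maximal Hamiltonian torus or that $\mu$ induces an isomorphism onto $H^2(Y)$.

\subsection{Outline of paper}

Section \ref{sec:framed} collects the facts we need about framed bundles. Theorem \ref{thm:main} is proved in section \ref{sec:construction}, by reduction to vector bundles of rank two. Theorems \ref{thm:count} and \ref{thm:dual} are proved in section \ref{sec:counting}, which ends with examples and the proof of Proposition \ref{prop:series}.

\begin{remark}
Cohomology of varieties is taken with complex coefficients. Conical symplectic resolutions have no odd cohomology \cite[Proposition 2.5]{BPW}. Their torus equivariant cohomology is therefore free, and injects into that of the fixed locus.
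\end{remark}

\section{Framed bundles}\label{sec:framed}

\subsection{} We begin with an elementary fact about weight lattices.

\begin{lem}\label{lem:lattice}
Let $k \in \{1,2\}$, and let $x \in P$ satisfy $|(x,\beta)| \le k$ for all $\beta \in R$. Then $|x - k\gamma| \ge |x|$ for all $\gamma \in Q$. Equality holds if and only if $\gamma$ is a sum of pairwise orthogonal roots $\beta$, each with $(x,\beta) = k$.
\end{lem}

\begin{proof}
Write $\gamma$ as a sum of $m$ roots, with $m$ minimal. No two of them have negative inner product, since their sum would then be a root or zero. Thus $|\gamma|^2 \ge 2m$, while $(x,\gamma) \le km$. Both claims follow from $|x - k\gamma|^2 - |x|^2 = k^2|\gamma|^2 - 2k(x,\gamma)$.
\end{proof}

In particular, $d(x) > 0$ if and only if $(x,\beta) \ge 2$ for some root $\beta$.

\subsection{Quiver varieties}\label{sec:quiver}

Let $\Gamma \subset SL(2,\C)$ be the finite group of type $R$, and let $S$ be the minimal resolution of $\C^2/\Gamma$. Its exceptional curves $\Sigma_i$ correspond to the simple roots $\beta_i$. For $x = \sum x_i \beta_i \in \h$ put $D_x = \sum x_i \Sigma_i$, so that $D_x \cdot D_y = -(x,y)$. Let $\beta_0$ be the lowest root. The tautological bundles $\mc{R}_j$ on $S$ are normalized by $\mc{R}_0 = \mc{O}$ and $\deg \mc{R}_j|_{\Sigma_i} = \delta_{ij}$.

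Resolving the origin of $[\mathbb{P}^2/\Gamma]$ gives an orbifold $\bar{S} = S \cup \ell$, where $\ell = [\mathbb{P}^1/\Gamma]$. Dilations of $\C^2$ act on $\bar{S}$ and fix $\ell$. Given a $\Gamma$-module $U$, a \textit{framed sheaf} is a torsion free sheaf $E$ on $\bar{S}$, locally free near $\ell$, with an isomorphism $E|_{\ell} \simeq U \otimes \mc{O}_{\ell}$. If $E$ is a framed vector bundle, then
\begin{equation}\label{eq:vanish}
H^0(E(-\ell)) = H^2(E(-\ell)) = 0.
\end{equation}
Indeed, $E(-k\ell)|_{\ell}$ has no sections for $k \ge 1$, so a section of $E(-\ell)$ vanishes to infinite order along $\ell$. The second equality follows by Serre duality, as $K_{\bar{S}} = \mc{O}(-3\ell)$.

\begin{thm}[Kronheimer--Nakajima \cite{KN}, Nakajima \cite{Nak07}]\label{thm:KN}
The framed sheaves with given $U$, $c_1$ and $\ch_2$ are parametrized by a quiver variety $\M$ for the affine diagram of $R$, with generic stability parameter. Moreover:
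\begin{enumerate}
\item Dilation induces the conical action on $\M$, and change of framing induces the Hamiltonian action of $GL(U)^{\Gamma}$.
\item At a vector bundle $E$, the tangent space is $H^1(\mc{E}nd(E)(-\ell))$. Up to a scalar, the symplectic form is $(a,b) \mapsto \int_S \tr(a \wedge b) \wedge \omega_S$.
\item The tautological bundle $\mc{V}_k$ on $\M$ has fiber $H^1(E \otimes \mc{R}_k^*(-\ell))$ at $E$. In the $K$-theory of $S \times \M$, the universal sheaf has class
$$
[\mc{E}] = \sum_j [\mc{R}_j] \boxtimes \Big( w_j - \sum_k (\beta_j,\beta_k) [\mc{V}_k] \Big),
$$
where the $w_j$ are the multiplicities of the irreducible $\Gamma$-modules in $U$.
\item Let $S_{\lambda}$ be the deformation of $S$ with parameter $\lambda \in \h$. Framed sheaves on $S_{\lambda}$ are parametrized in the same way by the quiver variety $\M_{\zeta(\lambda)}$ with complex moment map parameter $\zeta(\lambda)_k = (\lambda,\beta_k)$.
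\end{enumerate}
\end{thm}

The correspondence is given by a monad whose terms commute with base change, so $\M$ is a fine moduli space. It is connected \cite{CB}, and hence a conical symplectic resolution. If $A \subset GL(U)^{\Gamma}$ is a torus, then an $A$-fixed sheaf is a direct sum of framed sheaves, one for each weight space of $U$. Thus $\M^A$ is a disjoint union of products of quiver varieties.

\begin{lem}\label{lem:sub}
Let $A \subset GL(U)^{\Gamma}$ be a torus, and let $Z \subset \M$ be non-empty, closed and stable under $A \times \Cs$.
\begin{enumerate}
\item $Z$ contains a point fixed by $A \times \Cs$.
\item If $Z$ is irreducible, then any two distinct such points lie on a connected, complete, $A$-stable curve in $Z$.
\item If $Z$ is a smooth connected symplectic subvariety, then it is a conical symplectic resolution.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z_0$ be the fiber of $Z$ over the vertex of $\Spec \C[\M]$. It is projective and non-empty, so (1) is Borel's fixed point theorem.

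Suppose that $Z$ is irreducible. Then $\C[Z]$ is a graded domain, finite over $\C[\M]$. It is therefore non-negatively graded with only constants in degree zero, and $Z_0$ is connected by Stein factorization. Join the two points by a connected curve in $Z_0$. The closure of its $A$-orbit in the Chow variety contains a fixed cycle, and the support of this cycle is the curve required in (2).

For (3), it remains to see that $Z$ is generically finite over its image in $\Spec \C[\M]$. By \cite[Lemma 2.9]{Kal}, the restriction of the symplectic form to a dense open subset of $Z$ is pulled back from that image. The form is non-degenerate, so the general fiber is finite.
\end{proof}

\subsection{Ranks one and two}

For each $x \in P$ there is a unique framed line bundle $L_x$ of degree $(x,\beta_i)$ on $\Sigma_i$. Its framing character depends only on $x + Q$, and this identifies $P/Q$ with the character group of $\Gamma$. For $\gamma \in Q$ we have $L_{x - \gamma} = L_x(D_{\gamma})$. Hence both $\ch_2(L_x) + \frac{1}{2}|x|^2$ and $\chi(L_x(-\ell)) + \frac{1}{2}|x|^2$ are constant on each coset of $Q$.

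The bundles $\mc{R}_j$ of rank one give one shortest vector in each coset. They correspond to quiver varieties with all $\mc{V}_k = 0$, so $H^1(\mc{R}_j(-\ell)) = 0$. Together with (\ref{eq:vanish}), this gives
\begin{equation}\label{eq:h1}
\dim H^1(L_x(-\ell)) = d(x).
\end{equation}

Let $C(y,z)$ be the quiver variety containing $L_y \oplus L_z$. The torus $(\Cs)^2$ acts on it by rescaling the framings of the two summands.

\begin{prop}\label{prop:ranktwo}
Let $x = y - z$. Every sheaf in $C(y,z)$ is locally free if and only if $|(x,\beta)| \le 2$ for all $\beta \in R$. In this case the torus fixed points are the bundles $L_{y - \gamma} \oplus L_{z + \gamma}$, where $\gamma$ is a sum of pairwise orthogonal roots $\beta$ with $(x,\beta) = 2$.
\end{prop}

\begin{proof}
The fixed sheaves with the given framing and determinant are the sums $(L_{y-\gamma} \otimes I_1) \oplus (L_{z+\gamma} \otimes I_2)$, where $\gamma \in Q$ and $I_1,I_2$ are ideals of finite subschemes of $S$. Let $n$ be the total length of these subschemes. Comparing $\ch_2$, such a sum lies in $C(y,z)$ exactly when
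$$
|x - 2\gamma|^2 + 4n = |x|^2.
$$
If $(x,\beta) \ge 3$, then $\gamma = \beta$ and $n = (x,\beta) - 2$ give a sheaf that is not locally free. Otherwise, Lemma \ref{lem:lattice} shows that $n = 0$ and that $\gamma$ is as stated. The sheaves that are not locally free then form a closed stable subset without fixed points. This subset is empty by Lemma \ref{lem:sub}(1).
\end{proof}

\subsection{Principal bundles}

Fix a homomorphism $\rho : \Gamma \to T$. A \textit{framed $G$-bundle} is a principal $G$-bundle $\mc{P}$ on $\bar{S}$, with an isomorphism between $\mc{P}|_{\ell}$ and the flat bundle defined by $\rho$. Its adjoint bundle is a framed vector bundle with $U = \g$ and $c_1 = 0$. Let $\mc{B}$ be the moduli space of framed $G$-bundles whose adjoint bundle lies in a given $\M$.

\begin{prop}\label{prop:B}
The map $\mc{P} \mapsto \ad \mc{P}$ identifies $\mc{B}$ with a smooth, closed, symplectic subvariety of the locally free locus of $\M$. The tangent space at $\mc{P}$ is $H^1(\ad \mc{P}(-\ell))$.
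\end{prop}

\begin{proof}
For a vector bundle $E$ in $\M$, put $F = \mc{H}om(\wedge^2 E, E)$. The bracket of $\g$ is a section of $F|_{\ell}$, and it extends to $\bar{S}$ exactly when its image in $H^1(F(-\ell))$ is zero. By (\ref{eq:vanish}), these spaces form a vector bundle over the locally free locus, compatibly with base change. The existence of an extension therefore defines a closed subscheme, and over this subscheme the extension is unique.

The extended bracket satisfies the Jacobi identity, again by (\ref{eq:vanish}), because it does so on $\ell$. The determinant of its Killing form is a section of $(\det E)^{-2} \simeq \mc{O}$ that is non-zero on $\ell$, so it vanishes nowhere. Semisimple Lie algebras are rigid, so $E$ comes from a principal $\mathrm{Aut}(\g)$-bundle. Since $\bar{S}$ is simply connected, the given reduction to $G$ along $\ell$ extends uniquely. These arguments apply to families, so the closed subscheme is $\mc{B}$.

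Deformations of $\mc{P}$ are controlled by the cohomology of $\ad \mc{P}(-\ell)$, and are unobstructed by (\ref{eq:vanish}). Finally, the $G$-stable decomposition $\mathrm{End}(\g) = \g \oplus \g^{\perp}$ is orthogonal for the trace form. By Theorem \ref{thm:KN}(2), the tangent space to $\mc{B}$ is then an orthogonal direct summand of a symplectic vector space, and so is symplectic.
\end{proof}

Let $A \subset T$ be a subtorus. If $\mc{P}$ is fixed by $A$, then $\ad \mc{P}$ is graded by the characters of $A$. The bracket respects this grading because it does so on $\ell$. Thus $\mc{B}^A$ parametrizes framed bundles for the centralizer of $A$ in $G$.

\section{The resolution attached to a minuscule class}\label{sec:construction}

\subsection{} A pairing $\nu$ defines a framed $T$-bundle, for which the character $\alpha \in Q'$ gives the line bundle $L_{\nu(-,\alpha)}$. Every framed $T$-bundle arises from a unique $\nu$. Let $\rho$ be the framing homomorphism of this bundle, and let $\mc{B} \subset \M$ be the moduli space containing the induced $G$-bundle. We denote this point of $\mc{B}$ by $\nu$ as well. By (\ref{eq:h1}),
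\begin{equation}\label{eq:tangent}
T_{\nu} \mc{B} = \bigoplus_{\alpha \in R'} H^1(L_{\nu(-,\alpha)}(-\ell)) = \bigoplus_{\alpha \in R'} \C_{\alpha}^{\oplus d(\nu(-,\alpha))}.
\end{equation}
In particular, the $T$-fixed points of $\mc{B}$ are isolated, and hence are fixed by $\Cs$.

If $R' = A_1 = \{ \pm \alpha \}$, we put $\alpha_1 = \alpha$ and $\alpha_2 = 0$, and define $Y = C_{\nu,\alpha} = C(\nu(-,\alpha),0)$. Theorem \ref{thm:main} then follows from Proposition \ref{prop:ranktwo} and (\ref{eq:h1}). For the rest of this section, assume that $R'$ has rank at least two.

Given $\alpha \in R'$, choose a root $\alpha_1$ with $(\alpha_1,\alpha) = 1$, and put $\alpha_2 = \alpha_1 - \alpha$. Let $A = \ker \alpha \subset T$, and let $C_{\nu,\alpha}$ be the connected component of $\mc{B}^A$ through $\nu$. The subspace $\g_{\alpha_1} \oplus \g_{\alpha_2}$ is a weight space for $A$. It therefore gives a rank two summand $E$ of $\ad \mc{P}$ for each $\mc{P} \in C_{\nu,\alpha}$. At $\nu$ this summand is $L_y \oplus L_z$, where $y = \nu(-,\alpha_1)$ and $z = \nu(-,\alpha_2)$.

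\begin{lem}\label{lem:Levi}
The map $\mc{P} \mapsto E$ is an isomorphism from $C_{\nu,\alpha}$ onto the locally free locus of $C(y,z)$. If $\nu$ lies in a minuscule class, then $C_{\nu,\alpha} \simeq C(y,z)$ is closed in $\M$, and its $T$-fixed points form the $\alpha$-block of $\nu$.
\end{lem}

\begin{proof}
Let $H$ be the centralizer of $A$. Its action on $\g_{\alpha_1} \oplus \g_{\alpha_2}$ maps $[H,H]$ isomorphically onto $SL_2$, so
$$
H \simeq GL_2 \times_{\Cs} H/[H,H].
$$
A framed $H$-bundle is thus a framed bundle $E$ of rank two, together with a framed $H/[H,H]$-bundle inducing $\det E$. Framed torus bundles have neither deformations nor automorphisms, and the locally free locus of $C(y,z)$ is irreducible. This proves the first claim.

If the class of $\nu$ is minuscule, then all of $C(y,z)$ is locally free by Proposition \ref{prop:ranktwo}. Now $C(y,z)$ is one factor of a component of $\M^A$, and $C_{\nu,\alpha}$ is the image of a section of the projection to that factor. Hence it is closed.

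The fixed point $L_{y-\gamma} \oplus L_{z+\gamma}$ corresponds to $\nu - \gamma \otimes \alpha$. By Proposition \ref{prop:ranktwo}, every fixed point is reached from $\nu$ by switches involving $\alpha$. Applying that proposition at each fixed point shows that the fixed set is closed under such switches.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

Choose $\nu \in \mc{M}$, and let $Y$ be the connected component of $\mc{B}$ through $\nu$. By Lemma \ref{lem:Levi} it contains all of $\mc{M}$. It is open in its closure $\overline{Y} \subset \M$.

Let $Z \subset \overline{Y}$ be an irreducible $T$-stable curve through a point $\nu' \in \mc{M}$. We claim that every fixed point of $Z$ lies in $\mc{M}$. As $\nu'$ is an isolated fixed point, $T$ acts non-trivially on $Z$, and a subtorus $A$ of codimension one acts trivially. Then $A$ fixes a non-zero tangent vector to $Y$ at $\nu'$, so $A = \ker \alpha$ for some root $\alpha$, by (\ref{eq:tangent}). The dense open subset $Z \cap Y$ of $Z$ is therefore contained in $C_{\nu',\alpha}$. By Lemma \ref{lem:Levi} the latter is closed in $\M$, so it contains $Z$. The claim follows from the same lemma.

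Let $q \neq \nu$ be a point of $\overline{Y}$ fixed by $T \times \Cs$. By Lemma \ref{lem:sub}(2), a connected $T$-stable curve joins $\nu$ to $q$. Its irreducible components are $T$-stable and meet only at fixed points. Applying the claim to one component after another gives $q \in \mc{M}$.

It follows that $Y^T = \mc{M}$, and that the closed stable set $\overline{Y} \smallsetminus Y$ has no fixed point. By Lemma \ref{lem:sub}(1), $Y$ is closed in $\M$. Proposition \ref{prop:B} and Lemma \ref{lem:sub}(3) now show that $Y$ is a conical symplectic resolution. The identity component of the centralizer of $\rho(\Gamma)$ in $G$ contains $T$ and acts on $Y$, with moment map restricted from $\M$. The tangent weights are given by (\ref{eq:tangent}). \qed

\subsection{} The minuscule condition is also necessary.

\begin{prop}\label{prop:converse}
If the component $Y$ of $\mc{B}$ through $\nu$ is closed in $\M$, then the class of $\nu$ is minuscule.
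\end{prop}

\begin{proof}
Fix $\alpha$, and let $E_0 \in C(y,z)$. Place $E_0$ in a family $E$ over a smooth curve, all of whose other members are locally free. Away from finitely many points of the total space, Lemma \ref{lem:Levi} and its proof give an $H$-bundle, and hence a bundle of Lie algebras with $E$ as a summand.

The reflexive extension of this bundle is a flat family of framed torsion free sheaves. The family $E$ is itself reflexive, so it remains a summand. The special member lies in $\overline{Y} = Y$, and so its summand $E_0$ is locally free. Proposition \ref{prop:ranktwo} gives $|\nu(\beta,\alpha)| \le 2$ for all $\beta$. It also shows that the switches of $\nu$ lie in $Y$, so the argument applies throughout the class.
\end{proof}

\section{Counting resolutions}\label{sec:counting}

\subsection{} We first reduce the computation of $\mc{D}(Y)$ to fixed loci of subtori. In this subsection, $Y$ is any conical symplectic resolution with a Hamiltonian action of a torus $T$ that commutes with $\Cs$ and has finitely many fixed points. For $\eta \in H^2(Y)$ and $p,q \in Y^T$, let $\eta_p - \eta_q$ be the difference of the restrictions of an equivariant lift of $\eta$. It does not depend on the lift.

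We use the following results of Namikawa \cite{Nam11,Nam15}. There is a universal graded Poisson deformation $\mc{Y} \to H^2(Y)$, and every graded Poisson deformation of $Y$ is its pull-back along the period map. Let $\mc{X}$ be the affinization of $\mc{Y}$. Then $\eta \in \mc{D}(Y)$ if and only if $\mc{Y}_{\eta}$ is not affine, if and only if $\mc{X}_{\eta}$ is singular. The real chambers of $\mc{D}(Y)$ are the $W$-translates of the ample cones of the projective symplectic resolutions $Y_1$ of $X$. For each chamber, the universal deformation $\mc{Y}_1$ of the corresponding $Y_1$, with its base translated accordingly, is a projective crepant resolution of $\mc{X}$. It is an isomorphism away from $\mc{D}(Y)$.

\begin{lem}\label{lem:walls}
\begin{enumerate}
\item Each hyperplane in $\mc{D}(Y)$ has the form $\{ \eta_p = \eta_q \}$ for some $p \neq q$ in $Y^T$.
\item A class $\eta$ lies in $\mc{D}(Y)$ if and only if $\eta|_C \in \mc{D}(C)$ for some component $C$ of $Y^A$, where $A \subset T$ is a subtorus of codimension one.
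\end{enumerate}
\end{lem}

\begin{proof}
The action of $T$ extends fiberwise to $\mc{Y}$, and hence to $\mc{X}$ and to each $\mc{Y}_1$. Fixed loci of subtori in $\mc{Y}$ and $\mc{Y}_1$ are smooth over the base. A component $C$ of $Y^A$ is a conical symplectic resolution, as in Lemma \ref{lem:sub}(3). It extends to a component $\mc{C}$ of $\mc{Y}^A$, which is a graded Poisson deformation with period map $\eta \mapsto \eta|_C$. So $\eta|_C \in \mc{D}(C)$ if and only if $\mc{C}_{\eta}$ is not affine, if and only if the affinization of $\mc{C}$ has singular fiber at $\eta$. Since $\mc{C}_{\eta}$ is closed in $\mc{Y}_{\eta}$, this proves the ``if'' part of (2).

Let $\Pi \subset \mc{D}(Y)$ be a hyperplane. It supports a facet of some chamber, with corresponding family $\mc{Y}_1$. A rational class in the interior of that facet is nef on $Y_1$, and has degree zero on exactly one extremal ray of curves. Degenerate a curve in this ray, first by $\Cs$ and then by $T$, and take a component. We obtain a complete irreducible $T$-stable curve $Z \subset Y_1$ with $\Pi = [Z]^{\perp}$.

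The fixed sections of $\mc{Y}$ and $\mc{Y}_1$ agree away from $\mc{D}(Y)$, which identifies $Y_1^T$ with $Y^T$. In particular $T$ acts non-trivially on $Z$. Let $p,q$ be the two fixed points of $Z$. By localization, $\eta_p - \eta_q$ is $\eta \cdot Z$ times a non-zero weight. Up to a universal constant, $\eta_p - \eta_q$ is also the difference of the values of the moment map on the two fixed sections over $\eta$. It is therefore the same function of $\eta$ for $\mc{Y}$ as for $\mc{Y}_1$. This proves (1).

The curve $Z$ lies in a component $C_1$ of $Y_1^A$, for some $A$ of codimension one. Classes in the facet are nef but not ample on $C_1$, so all of $\Pi$ restricts into $\mc{D}(C_1)$. The component $\mc{C}_1$ of $\mc{Y}_1^A$ agrees with some component $\mc{C}$ of $\mc{Y}^A$ away from $\mc{D}(Y)$. These two have the same affinization, namely the normalization of their common image in $\mc{X}$. By the first paragraph, $\Pi$ restricts into $\mc{D}(C)$.
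\end{proof}

\subsection{Rank two}

We need three further facts about a quiver variety $\M$ of affine type. Put $\kappa(\zeta) = \sum_k \zeta_k c_1(\mc{V}_k)$.
\begin{itemize}
\item The map $\kappa$ is onto $H^2(\M)$, by \cite{MN}.
\item The period of $\M_{\zeta}$ is a fixed non-zero multiple of $\kappa(\zeta)$; see \cite[Section 3.2]{Los}.
\item The variety $\M_{\zeta}$ is affine outside finitely many hyperplanes, each defined by an affine root \cite{Nak94}.
\end{itemize}

\begin{prop}\label{prop:walls2}
Let $\nu$ lie in a minuscule class, and put $C = C_{\nu,\alpha}$. The restrictions of classes in $H^2_T(C)$ to $C^T$ are exactly the functions $\nu' \mapsto \nu'(\lambda,-) + \mathrm{const}$, with $\lambda \in \h$. Moreover, $\mc{D}(C)$ is the union of the hyperplanes $\{ \eta_{\nu'} = \eta_{\nu''} \}$, where $\nu' \mapsto \nu''$ runs over the switches in $C^T$ involving $\alpha$.
\end{prop}

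\begin{proof}
Identify $C$ with $C(y,z)$, and let $\mc{E}$ be the universal bundle of rank two. Define $\mu_C(\lambda) = \int_{D_{\lambda}} \ch_2(\mc{E})$. At the fixed point $\nu' = \nu - \gamma \otimes \alpha$, this class restricts to
$$
(y - \gamma,\lambda)\alpha_1 + (z + \gamma,\lambda)\alpha_2 = \mathrm{const} - (\gamma,\lambda)\alpha,
$$
which differs from $\nu'(\lambda,-)$ by a constant. By Theorem \ref{thm:KN}(3), its image in $H^2(C)$ is $-\kappa(\zeta(\lambda))$.

We next show that $\mu_C$ is onto $H^2(C)$. Put $h_k(u) = \dim H^1(L_u \otimes \mc{R}_k^*(-\ell))$. By (\ref{eq:vanish}) and Riemann--Roch, on each coset of $Q$ this is $\frac{1}{2} \mathrm{rk}(\mc{R}_k) |u|^2$ plus an affine function of $u$. The restriction of $c_1(\mc{V}_k)$ to $\nu'$ is
$$
h_k(y-\gamma)\alpha_1 + h_k(z+\gamma)\alpha_2 = \tfrac{1}{2} \mathrm{rk}(\mc{V}_k)(\alpha_1 + \alpha_2) + \tfrac{1}{2} \big( h_k(y-\gamma) - h_k(z+\gamma) \big) \alpha.
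$$
The terms quadratic in $\gamma$ cancel. Hence $c_1(\mc{V}_k)$ agrees with some $\mu_C(\lambda)$ at all fixed points, up to a constant. Since $\kappa$ is onto, so is $\mu_C$. This proves the first claim.

Consider a switch with roots $\beta$ and $\alpha$. Changing the base point, we may assume that it starts at $L_y \oplus L_z$, so that $(y-z,\beta) = 2$. For general $\lambda \in \beta^{\perp}$, the surface $S_{\lambda}$ contains a smooth rational curve $\Sigma$ of class $\pm\beta$. Exchanging $y$ with $z$ and $\beta$ with $-\beta$ if necessary, we take this class to be $\beta$. The deformations of $L_{y-\beta}$ and $L_z$ to $S_{\lambda}$ have the same degree $e$ on $\Sigma$. The kernels of the surjections
$$
L_{y-\beta} \oplus L_z \longrightarrow \mc{O}_{\Sigma}(e)
$$
form a family of framed bundles over $\mathbb{P}^1$. It contains both $L_y \oplus L_z$ and $L_{y-\beta} \oplus L_{z+\beta}$, so it is a complete curve in $C(y,z)_{\zeta(\lambda)}$. Therefore $\mc{D}(C)$ contains $\mu_C(\beta^{\perp})$, which is the hyperplane attached to the switch.

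Conversely, let $\Pi \subset \mc{D}(C)$ be a hyperplane. By Lemma \ref{lem:walls}(1), it is defined by two distinct fixed points, which we may take to be $L_y \oplus L_z$ and $L_{y-\gamma} \oplus L_{z+\gamma}$. Then $\mu_C^{-1}(\Pi) = \gamma^{\perp}$. On the other hand, $\kappa^{-1}(\Pi)$ is the hyperplane of an affine root, so its preimage under $\lambda \mapsto \zeta(\lambda)$ is either $\h$ or a root hyperplane. Thus $\gamma = k\beta$ for a root $\beta$ and an integer $k \ge 1$. Proposition \ref{prop:ranktwo} gives
$$
2k^2 = |\gamma|^2 = (y-z,\gamma) \le 2k.
$$
So $k = 1$, and the two fixed points differ by a switch.
\end{proof}

\subsection{The proof of Theorem \ref{thm:count}}

Since $H^*_T(Y)$ is free, the Chang--Skjelbred lemma \cite{CS} applies. It says that the image of $H^*_T(Y)$ in $H^*_T(Y^T)$ is the intersection of the images of the rings $H^*_T(Y^A)$, where $A$ runs over the subtori of codimension one.

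Every component of $Y^A$ contains a fixed point. By (\ref{eq:tangent}), those of positive dimension are among the varieties $C_{\nu,\alpha}$. The first claim of Proposition \ref{prop:walls2} therefore gives $H^2(Y) \simeq \mf{c}$. The second claim, with Lemma \ref{lem:walls}(2), gives $\mc{D}(Y) = \mc{D}$. The number of resolutions is now given by (\ref{eq:count}). \qed

\subsection{The proof of Theorem \ref{thm:dual}}

Let $\mc{P}$ be the universal $G$-bundle on $S \times Y$; for $R' = A_1$ this is the projectivization of $\mc{E}$. Let $h'$ be the Coxeter number of $R'$, so that $\sum_{\alpha \in R'} (u,\alpha)\alpha = 2h'u$ for $u \in \h'$. Define
$$
\mu_0(\lambda) = \frac{1}{2h'} \int_{D_{\lambda}} \ch_2(\ad \mc{P}) \in H^2_{T \times \Cs}(Y).
$$
The $\Cs$-equivariant first Chern class of $L_x|_S$ is $-[D_x]$. This is clear for $x \in Q$, and follows for all $x \in P$ by additivity. Bryan and Gholampour \cite[Section 2.2]{BG} computed the equivariant triple intersections
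$$
\int_S [D_x][D_y][D_z] = -t \sum_{\beta > 0} (x,\beta)(y,\beta)(z,\beta).
$$
Hence
\begin{align*}
\mu_0(\lambda)|_{\nu} &= \frac{1}{4h'} \sum_{\alpha \in R'} \int_{D_{\lambda}} \big( \alpha - [D_{\nu(-,\alpha)}] \big)^2 \\
&= \frac{1}{2h'} \sum_{\alpha \in R'} \nu(\lambda,\alpha)\alpha - \frac{t}{4h'} \sum_{\beta > 0} (\lambda,\beta) \sum_{\alpha \in R'} \nu(\beta,\alpha)^2 \\
&= \nu(\lambda,-) - \frac{t}{2} \sum_{\beta > 0} (\lambda,\beta) \, |\nu(\beta,-)|^2.
\end{align*}
Switches do not change $\nu(\beta,-)$ modulo $Q'$. So $\frac{1}{2}|\nu(\beta,-)|^2 - d(\nu(\beta,-))$ is independent of $\nu \in \mc{M}$. By Theorem \ref{thm:main} for the transposed class, $d(\nu(\beta,-))$ is the multiplicity of $\beta$ in $T_{\nu}Y^!$. Adding to $\mu_0(\lambda)$ a suitable multiple of $t$, linear in $\lambda$, we obtain a map $\mu$ satisfying (1).

The image of $\mu(\lambda)$ in $\mf{c}$ is the function $\nu \mapsto \nu(\lambda,-)$. By Theorem \ref{thm:count}, it lies in $\mc{D}$ if and only if $(\lambda,\beta) = 0$ for some root $\beta$ occurring in a switch. By Lemma \ref{lem:lattice}, these are the roots with $d(\nu(\beta,-)) > 0$ for some $\nu \in \mc{M}$. They are therefore the tangent weights of $Y^!$, which proves (2). \qed

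\subsection{Type $A$}\label{sec:typeA}

Let $R' = A_{N-1}$ and $\nu = \sum_j x_j \otimes e_j$, where each $x_j$ is a weight of a minuscule representation of type $R$. A switch replaces a pair $(x_i,x_j)$ with $(x_i,\beta) = 1$ and $(x_j,\beta) = -1$ by $(x_i - \beta, x_j + \beta)$. The entries stay in their Weyl group orbits, so the class is minuscule.

The quiver variety $\M$ containing $\bigoplus_j L_{x_j}$ has $\mc{V}_0 = 0$ by (\ref{eq:h1}). It is thus a quiver variety of finite type $R$ with minuscule framing, and it consists of vector bundles. Projectivization identifies it with a component of $\mc{B}$, which is $Y$.

Two tuples whose corresponding entries lie in the same orbits, and which have the same sum, give bundles with the same framing, $c_1$ and $\ch_2$. As $\M$ is connected, Theorem \ref{thm:main} shows that such tuples are related by switches. They also label the fixed points of the convolution resolution of a slice in the affine Grassmannian, which is the usual dual of $\M$; see \cite{BLPW,Kam}.

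\subsection{The series $D_{2m}$}

We prove Proposition \ref{prop:series}. Consider the pairings $\sum_i e_i \otimes x_i$, with each $x_i$ in the Weyl group orbit of $\omega$. The roots of $R$ are $\pm e_i \pm e_j$, so these pairings are bounded by two on pairs of roots. A switch applies the reflection in $\alpha$ to two of the $x_i$. Hence the class $\mc{M}$ of $\nu = \sum_i e_i \otimes \omega$ is minuscule.

We have $\nu(-,\alpha) = (\omega,\alpha)(1,\dots,1) \in Q$. So $\rho$ is trivial and $G$ acts on $Y$. Each of the $2 \dim G/P_{\omega}$ roots not orthogonal to $\omega$ has multiplicity $m$ in $T_{\nu}Y$. In $T_{\nu}Y^!$, each of the $2m(2m-1)$ roots $\pm(e_i + e_j)$ has multiplicity $d(2\omega)$, and the other roots do not occur. This gives both dimensions.

We claim that $\mc{M}$ consists of all tuples whose sum $s$ lies in $2m\omega + 2Q'$. Switches preserve this condition. If $(s,\alpha) \ge 2$, then two entries satisfy $(x_i,\alpha) = (x_j,\alpha) = 1$, and a switch replaces $s$ by $s - 2\alpha$. When $(s,\alpha) \ge 3$ this shortens $s$, so we may assume that $|(s,\alpha)| \le 2$ for all $\alpha$. By Lemma \ref{lem:lattice}, any two such vectors in one coset of $2Q'$ are related by steps of the same kind. Thus any two of our tuples can be brought to the same sum. The claim now follows from section \ref{sec:typeA}, applied to the pair $(R', A_{2m-1})$.

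Let $R' = E_7$, so that $\dim G/P_{\omega} = 27$ and $d(2\omega) = 3$. The Euler characteristic of both varieties is $|\mc{M}|$. Summing over the characters of $Q'/2Q'$ gives
$$
|\mc{M}| = \frac{1}{128} \sum_{u \in P'/2P'} \Big( \sum_{x} (-1)^{(u,x-\omega)} \Big)^{2m},
$$
where $x$ runs over the $56$ weights in the orbit of $\omega$. For $u = 0$ the inner sum is $56$. The $63$ non-zero elements of $Q'/2P'$ are represented by roots. A root is orthogonal to $32$ of the weights and pairs to $\pm 1$ with the other $24$, so the inner sum is $\pm 8$. If $u \notin Q'$, then $(u,2x)$ is odd and the terms for $x$ and $-x$ cancel. Therefore $|\mc{M}| = (56^{2m} + 63 \cdot 8^{2m})/128$. \qed

\end{document}
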